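# Learning the dimension of a fractal boundary from one binary image

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Gaussian random field of regularity $H\in(0,1)$ is thresholded, and the resulting two-colour pattern is recorded on $n^d$ pixels of a fixed window. The boundary between the colours has fractal dimension $D=d-H$. We show that the optimal rate for estimating $D$ from one such image is $n^{-D/2}$, for every $d$ and every $H$. The estimator compares the numbers of discordant pixel pairs at a few distances and cancels their correction terms through an estimating equation. We derive a non-asymptotic risk bound and a matching bound on the Fisher information of the whole image. The method also gives two limit theorems. The first is a normal limit for the estimator, with an observable normalization. The second describes how the number of crossings of a fixed level by a sampled fractional Brownian motion fluctuates around the local time, for all $H>1/5$.

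## 1 Introduction

Coastlines, cloud outlines and pore boundaries are commonly summarized by a fractal dimension. Since Mandelbrot (1975), a standard model for such a boundary has been a level set of a rough Gaussian random field. If the field is defined on $\mathbb R^d$ and has regularity $H$, its level sets have dimension $D=d-H$; see Adler (1981). The data are usually a single picture, whose pixels only tell on which side of the boundary they lie. The dimension is then read from the slope of a log-log plot of counts.

We ask how accurately this dimension can be measured. The existing statistical theory concerns the case where the *values* of the field are observed. The benchmark rate is then $n^{-d/2}$ for $n^d$ grid points. See Constantine and Hall (1994), Kent and Wood (1997), and the review by Gneiting et al. (2012). Irregular designs and likelihood methods are treated by Loh (2015), Korte-Stapff et al. (2024), and Simas and Wallin (2026). Hall and Wood (1993) study box counting for the graph of a process. Feuerverger et al. (1994) use level crossings, but average them over the levels. Chan and Wood (2004) allow an unknown smooth transformation of the field. None of these settings covers one thresholded image.

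For one fixed level and $d=1$, normalized crossing counts converge to the local time (Azaïs and Wschebor, 1996; Podolskij and Rosenbaum, 2018), and this yields consistent estimators. Jacod (1998) found the fluctuations of these counts for diffusions, where $H=1/2$. For other values of $H$, Hu et al. (2014) and Jaramillo et al. (2021, 2023) obtain second-order results for functionals of the position of the process. A crossing, however, depends on both the position and the increment. To our knowledge, the optimal rate for estimating $D$ from a binary image has not been determined in any dimension.

We prove that this rate is $n^{-D/2}$, for all $d\ge1$ and $H\in(0,1)$. The effective sample size is therefore the number of boundary pixels. The lower bound applies to every function of the image. The estimator attaining it needs no knowledge of the threshold, the variance, a smooth trend or a geometric anisotropy. The optimality concerns the rate only: we do not determine the smallest asymptotic variance.

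Our starting point is an idea of Kassi, Klutchnikoff and Patilea (2023) for samples of random surfaces. They expand the mean squared increment in powers of the lag and estimate the leading exponent from the ratio at two lags. They then remove one power by combining two lags with weights determined by its exponent. We apply this to the image itself, whose squared increments indicate discordant pixel pairs, and we repeat the removal until all the harmful powers are gone. Independent surfaces are not available here. Their role is played by the fine-scale details of one field, which are independent at distant locations given the coarser scales.

Several other ideas are borrowed. Repeated removal is a form of Richardson extrapolation, and Chong et al. (2024) use a related device for rough volatility. The decomposition into scales of finite range is familiar from multiplicative chaos; see Bacry and Muzy (2003). Our lower bound is inspired by the revealment arguments of Schramm and Steif (2010) and Dewan and Muirhead (2023) in percolation.

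Section 2 describes the data and the class of fields. Section 3 builds the estimating equation. Section 4 gives the upper and lower bounds, and Section 5 the two limit theorems. All proofs are in the Appendix.

## 2 The framework

### 2.1 Data

Divide the window $U=[1,2]^d$ into $n^d$ cubic pixels of side $h=1/n$. For one realization of a continuous random field $X$, we observe
$$\xi(x)=\mathbf 1\{X(x)>0\}$$
at the pixel centres. An unknown threshold can be absorbed into the mean of $X$. The model therefore also covers thresholding after an unknown strictly increasing transformation.

Let $e$ be the first coordinate vector, and set
$$I(x,s)=\{\xi(x+se)-\xi(x-se)\}^2 .$$
For a fixed integer $q\geq1$, let $U_n$ be the set of pixel centres at distance at least $2^qh$ from $\partial U$. Our estimator uses only the counts
$$N_j=\sum_{x\in U_n}I(x,2^jh),\qquad j=0,\dots,q .$$

### 2.2 A class of random fields

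**Definition 1.** Let $H\in(0,1)$. The class $\mathcal G^H$ consists of the fields $X(x)=\mu(x)+X_0(\mathsf Mx)$, where $\mu\in C^\infty(\mathbb R^d)$, $\mathsf M$ is an invertible matrix, and $X_0$ is a centred continuous Gaussian field satisfying one of the following conditions.

**(H1)** $X_0$ is a fractional Brownian field: $X_0(0)=0$ and $\mathbb E\{X_0(x)-X_0(y)\}^2=\varsigma^2|x-y|^{2H}$ for some $\varsigma>0$.

**(H2)** $X_0$ is stationary, with spectral density $f(\omega)\asymp(1+|\omega|)^{-2H-d}$. Moreover, for some $\varepsilon>0$,
$$f(\omega)=|\omega|^{-2H-d}\Big\{\sum_{\gamma\in\Gamma}f_\gamma|\omega|^{-\gamma}+O(|\omega|^{-d/2-\varepsilon})\Big\},\qquad|\omega|\to\infty .$$
Here $\Gamma$ is a finite set of numbers $\gamma=2aH+2b$, with $a,b\in\mathbb N=\{0,1,\dots\}$, such that $2H+\gamma$ is not an even integer.

Condition (H2) holds for the Matérn density $\varsigma^2(\lambda_0^2+|\omega|^2)^{-H-d/2}$. By the asymptotic series for stable densities (Kolokoltsov, 2000), it also holds for the covariance $\exp(-|x|^{2H})$. All the ingredients of Definition 1 are unknown. Throughout, $D=d-H$.

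## 3 Dimension estimation approach

A picture of one colour has no boundary to measure, and such a picture occurs with positive probability. We therefore begin with the event on which $D$ can be recovered.

**Proposition 1.** *Let $X\in\mathcal G^H$. There is a random variable $\ell\ge0$, a positive constant multiple of the local time of $X$ on $U$ at level zero, such that*
$$n^{-D}N_j\to2^{jH}\ell\quad\text{in probability},\qquad j=0,\dots,q .$$
*We have $\mathbb P(\ell>0)>0$. If $d\ge2$, then almost surely $\ell>0$ if and only if $X$ takes both signs on $U$.*

The random factor cancels in a ratio. Hence
$$\widetilde H=\frac{\log N_1-\log N_0}{\log2}$$
is consistent on $\{\ell>0\}$.

### 3.1 An estimating equation for $H$

The probability of a discordant pair at lag $s$ has leading order $s^H$. Its corrections have exponents $H+\nu_{ab}(H)$, where
$$\nu_{ab}(H)=2aH+2b(1-H),\qquad(a,b)\in\mathbb N^2 .$$
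The same exponents appear when we condition on the features of $X$ above any given scale (Lemma 2). Only the coefficients change. A linear combination of the counts that cancels these powers thus removes both the bias and the random fluctuations coming from coarse scales.

Call a finite set $\mathcal K\subset\mathbb N^2$ *admissible for $H$* if it contains every $(a,b)$ with $\nu_{ab}(H)\le D/2$. In particular, it contains $(0,0)$. Take $q=|\mathcal K|$ and define, for $\eta\in\mathbb R$,
$$P_\eta(z)=\prod_{(a,b)\in\mathcal K}\big(z-2^{\eta+\nu_{ab}(\eta)}\big)=\sum_{j=0}^q\pi_j(\eta)z^j,\qquad T(\eta)=\sum_{j=0}^q\pi_j(\eta)N_j .$$

**Proposition 2.** *Assume (H1), let $\mathcal K$ be admissible for $H$, and put $\kappa_0=\min\{2H,2-2H,D/4\}$. There are constants $C$ and $n_0$ such that, for $n\ge n_0$,*
$$\mathbb E\,T(H)^2\le Cn^D,\qquad\max_{j\le q}\mathbb E(N_j-2^{jH}N_0)^2\le Cn^{2D-2\kappa_0}.$$

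### 3.2 The estimator

Let $\widehat H$ be the zero of $T$ closest to $\widetilde H$, the smaller one in case of a tie, and let $\widehat D=d-\widehat H$. Set $\widehat H=1/2$ when this is undefined.

For $\mathcal K=\{(0,0)\}$ we get $\widehat H=\widetilde H$. This choice is admissible when $d=1$ and $H>1/5$, and when $d=2$ and $2/5<H<2/3$. In the plane, the set $\{(0,0),(1,0),(0,1)\}$ uses four counts and is admissible for $2/9<H<6/7$.

On any compact range of $H$, one finite set is admissible throughout. Without such a range, one can take $\{(a,b):\nu_{ab}(\widetilde H)\le d/2\}$, with $\widetilde H$ computed for $q=1$. On $\{\ell>0\}$, with probability tending to one, this set is admissible and belongs to a fixed finite family. The rate of convergence below is then preserved.

## 4 Non-asymptotic results

### 4.1 A risk bound for the estimator

**Proposition 3.** *Under the conditions of Proposition 2, there are $C$ and $n_0$ such that, for all $n\ge n_0$ and $u,\epsilon>0$,*
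$$\mathbb P\big(|\widehat D-D|>u\,n^{-D/2},\ N_0\ge\epsilon n^D\big)\le C\epsilon^{-2}\big(u^{-2}+n^{-2\kappa_0}\big).$$
*The constants are uniform when $(H,\varsigma,\mathsf M)$ ranges over a compact parameter set on which $\mathcal K$ is admissible, and $\mu$ ranges over a bounded subset of $C^\infty$.*

### 4.2 A lower bound for all estimators

Let $X_{0,\theta}$ be the fractional Brownian field, or the Matérn field, with regularity $H+\theta$ and with its other parameters fixed. Let $\mathbb P_\theta$ be the law of the image of
$$X_\theta(x)=\mu(x)+n^\theta X_{0,\theta}(\mathsf Mx).$$
When $\mu=0$, the factor $n^\theta$ does not affect the image. In that case the bound below holds even if the regularity is the only unknown parameter.

**Proposition 4.** *There are $C$ and $n_0$ such that, for $n\ge n_0$ and $|\theta|\le1/\log n$, the Fisher information of the family $(\mathbb P_\theta)$ is at most $Cn^D$, and*
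$$\|\mathbb P_\theta-\mathbb P_0\|_{TV}\le C|\theta|n^{D/2}.$$

**Corollary 1.** *Let $u\in(0,1]$ and $\theta=un^{-D/2}$. For $n$ large, every estimator $\check D$ and every event $\mathcal E$ determined by the image satisfy*
$$\mathbb P_0\big(|\check D-D|\ge\theta/2,\ \mathcal E\big)+\mathbb P_\theta\big(|\check D-(D-\theta)|\ge\theta/2,\ \mathcal E\big)\ge\mathbb P_0(\mathcal E)-Cu .$$

Take $\mathcal E=\{N_0\ge\epsilon n^D\}$, whose probability stays away from zero when $\epsilon$ is small. This shows that the obstruction is not caused by pictures of one colour. Proposition 3 and Corollary 1 together identify $n^{-D/2}$ as the minimax rate for fractional Brownian level sets.

## 5 Applications

### 5.1 The limit law of the dimension estimator

The next result holds on the whole class of Definition 1. In particular, the rate $n^{-D/2}$ is also attained for Matérn fields.

**Proposition 5.** *Let $X\in\mathcal G^H$ and let $\mathcal K$ be admissible for $H$. Conditionally on $\{\ell>0\}$,*
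$$\sqrt{N_0}\,(\widehat D-D)\longrightarrow\mathcal N(0,v)\quad\text{in distribution},$$
*where $v\in(0,\infty)$ depends only on $d$, $H$, $\mathsf M$ and $\mathcal K$.*

Thus the threshold, the trend, the variance and the range affect the asymptotic precision only through the observed count $N_0$.

### 5.2 Crossings of a fixed level

Let $d=1$, and let $C_n$ be the number of sign changes in the sequence $X(1+i/n)$, $0\le i\le n$. Under (H1) with constant $\mu$, this is the number of crossings of a fixed level by a sampled fractional Brownian motion.

**Proposition 6.** *Let $d=1$, $1/5<H<1$ and $X\in\mathcal G^H$. There is a constant $v'>0$ such that*
$$n^{(1-H)/2}\big(n^{H-1}C_n-2^{-H}\ell\big)\longrightarrow\sqrt{v'\ell}\;\mathcal N$$
*stably in law, where $\mathcal N$ is standard normal and independent of $X$.*

For $H=1/2$, this is the rate $n^{1/4}$ of Jacod (1998). The condition $H>1/5$ makes the first correction, of relative order $n^{-2H}$, negligible.

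## A Proofs

We write $\lesssim$ for an inequality up to a constant independent of $n$, of the location and of the scale. The norm of $L^2(\mathbb P)$ is $\|\cdot\|_2$, and $\phi_v$ is the $\mathcal N(0,v)$ density.

### A.1 A decomposition into scales

Fix a smooth, non-negative, non-zero function $\psi(x)=\psi_0(|\mathsf Mx|)$ supported in the unit ball. Let $W$ be white noise on $\mathbb R^d\times(0,\infty)$. Given $r_0\le1/4$ and a positive continuous function $w$ on $[0,r_0]$, define
$$Y_r(x)=\int_{\rho\le r}\psi\Big(\frac{x-y}\rho\Big)w(\rho)^{1/2}\rho^{H-(d+1)/2}\,W(dy,d\rho),\qquad r\le r_0 .\tag{1}$$
This field is stationary and has range of dependence $2r$. Its covariance and spectral density are
$$\int_0^r(\psi*\psi)(x/\rho)\,w(\rho)\rho^{2H-1}d\rho,\qquad(2\pi)^{-d}\int_0^r|\hat\psi(\rho\omega)|^2w(\rho)\rho^{2H+d-1}d\rho .\tag{2}$$

For every result except Proposition 4, it suffices to treat the model
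$$X=S+Y_{r_0},\qquad w(\rho)=\sum_{\gamma\in\Gamma}w_\gamma\rho^\gamma,\tag{3}$$
where $S$ is a Gaussian field with smooth paths, possibly deterministic, and independent of the noise at scales $\rho\le r_0$. We justify this in the two cases.

Under (H1), take $w$ constant and $r_0=1/4$. In (1), replace $\psi((x-y)/\rho)$ by $\psi((x-y)/\rho)-\psi(-y/\rho)$ and integrate over all $\rho>0$. By scaling and symmetry, the result has the law of $X_0(\mathsf M\,\cdot)$ for a suitable $w$. The part with $\rho>r_0$ is smooth. The rest is $Y_{r_0}(x)-Y_{r_0}(0)$. The variable $Y_{r_0}(0)$ is independent of the restriction of $Y_{r_0}$ to $U$, so it may be replaced by an independent copy. Hence (3) holds in law on $U$.

Under (H2), note that for $r=r_0$ the term $\rho^\gamma$ of $w$ contributes a positive multiple of $|\mathsf M^{-\top}\omega|^{-2H-d-\gamma}$ to the density in (2), up to a rapidly decreasing error. Choose the $w_\gamma$ to match the expansion in (H2), and then $r_0$ so small that $w>0$. We use the following criterion (Skorokhod and Yadrenko, 1973; Stein, 2004). If $f,\tilde f\asymp(1+|\omega|)^{-2H-d}$ and $(f-\tilde f)/f\in L^2(\mathbb R^d)$, the corresponding centred Gaussian laws on a bounded set are equivalent. Thus the law of $X$ on $U$ is equivalent to that of (3) with $S=\mu$. Null sets, convergence in probability and stable convergence are preserved by this change of measure.

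In model (3), let $\mathcal F_r$ be generated by $S$ and the noise at scales in $(r,r_0]$. The field $m_r=X-Y_r$ is smooth and $\mathcal F_r$-measurable, and $Y_r$ is independent of $\mathcal F_r$. Let $p_r$ be the density of $Y_r(x)$, whose variance is of order $r^{2H}$.

### A.2 Four lemmas

**Lemma 1.** *Let $G$ be a Gaussian variable with bounded mean and with variance bounded above and away from zero. Let $\Lambda$ be the supremum of the absolute value of a separable process that is jointly Gaussian with $G$, and assume $\mathbb E\Lambda\lesssim1$. For every fixed $K$ and all $\epsilon\in(0,1]$,*
$$\mathbb E\big[(1+\Lambda)^K(1+|G|/\epsilon)^{-2}\big]\lesssim\epsilon .$$

*Proof.* Regress the process on $G$. The regression coefficients are bounded, so $\Lambda\le\Lambda'+C|G-\mathbb EG|$, where $\Lambda'$ is independent of $G$ and has bounded mean. Its moments are bounded by Gaussian concentration. The density of $G$ multiplied by $(1+|z|)^K$ is bounded, and $\int(1+|z|/\epsilon)^{-2}dz=2\epsilon$. ∎

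A discordant pair requires $|X(x+se)|\le|X(x+se)-X(x-se)|$. Lemma 1 therefore gives
$$\mathbb EI(x,s)\lesssim s^H.\tag{4}$$
For a large fixed integer $K$, put
$$\Lambda_r(x)=\max_{1\le k\le K}\sup_{|\tau|\le1}r^{k-H}|\partial_e^km_r(x+r\tau e)|,\qquad\Xi_r(x)=\frac{\{1+\Lambda_r(x)\}^K}{\{1+|m_r(x)|/r^H\}^2}.$$
Since $H<1$, we have $\|\partial_e^km_r(x)\|_2\lesssim r^{H-k}$ for $k\ge1$. Bounding the supremum with one more derivative gives $\mathbb E\Lambda_r(x)\lesssim1$. By Lemma 1 for $r\le r_0/2$, and trivially otherwise,
$$\mathbb E\,\Xi_r(x)^2\lesssim r^H.\tag{5}$$

**Lemma 2.** *Fix $\kappa>0$ and take $K$ large enough. There are constants $t_0,c_*>0$ and $\mathcal F_r$-measurable coefficients $c_{ab}(x,r)$, with $|c_{ab}(x,r)|\lesssim\Xi_r(x)$, such that, for $t=s/r\le t_0$,*
$$\Big|\mathbb E[I(x,s)\mid\mathcal F_r]-\sum_{\nu_{ab}(H)<\kappa}c_{ab}(x,r)\,t^{H+\nu_{ab}(H)}\Big|\lesssim t^{H+\kappa}\,\Xi_r(x).$$
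*Moreover, $c_{00}(x,r)=c_*r^Hp_r(m_r(x))$, and $c_*/\sqrt{w(0)}$ depends only on $d$, $H$ and $\psi$.*

*Proof.* Set
$$A=\frac{X(x+se)+X(x-se)}{2r^H},\qquad B=\frac{X(x+se)-X(x-se)}{2r^H}.$$
Almost surely, $I(x,s)=\mathbf 1\{|A|<|B|\}$. Given $\mathcal F_r$, the variables $A$ and $B$ are independent Gaussians, because $Y_r$ is stationary. Their conditional variances add up to $v_r=r^{-2H}\operatorname{Var}Y_r(x)\asymp1$. Their conditional means are $\bar m(t)$ and $t\,\dot m(t)$, where
$$\bar m(\tau)=\frac{m_r(x+r\tau e)+m_r(x-r\tau e)}{2r^H},\qquad\dot m(\tau)=\frac{r^{1-H}}2\int_{-1}^1\partial_em_r(x+r\tau ye)\,dy .$$
Both functions are even. On $[-1,1]$, the functions $\bar m-\bar m(0)$ and $\dot m$, and their derivatives of order less than $K$, are bounded by $C\Lambda_r(x)$.

Let $\Psi(z)=\{(\psi*\psi)(0)-(\psi*\psi)(2ze)\}/2$. This function is smooth, even, bounded, non-negative and vanishes at zero. By (2),
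$$\operatorname{Var}(B\mid\mathcal F_r)=\sum_\gamma w_\gamma r^\gamma J_{2H+\gamma}(t),\qquad J_\lambda(t)=t^\lambda\int_t^\infty\Psi(z)z^{-\lambda-1}dz .$$
On $[0,1]$, subtract from $\Psi$ a Taylor polynomial of degree exceeding $\lambda$, and integrate that polynomial explicitly. Since $\lambda$ is not an even integer, no logarithm appears. We obtain
$$J_\lambda(t)=k_\lambda t^\lambda+t^2j_\lambda(t),$$
with $j_\lambda$ smooth and even, and $k_{2H}=\int_0^\infty\Psi(z)z^{-2H-1}dz>0$.

Put $\alpha=t^H$ and $\beta=t^{1-H}$, so that $t=\alpha\beta$. For $\gamma=2aH+2b$,
$$\alpha^{-2}J_{2H+\gamma}(t)=k_{2H+\gamma}\,\alpha^{2a}(\alpha\beta)^{2b}+\beta^2j_{2H+\gamma}(\alpha\beta).$$
Hence $\operatorname{Var}(B\mid\mathcal F_r)=\alpha^2V(\alpha,\beta)$. The function $V$ is smooth uniformly in $r$, is even in each argument, and satisfies $V(0,0)=w(0)k_{2H}$. It follows that $\mathbb E[I(x,s)\mid\mathcal F_r]=\alpha F(\alpha,\beta)$, where
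$$F(\alpha,\beta)=\int_{\mathbb R}|z|\,\phi_V\big(z-\beta\dot m(\alpha\beta)\big)\int_{-1}^1\phi_{v_r-\alpha^2V}\big(\alpha zy-\bar m(\alpha\beta)\big)\,dy\,dz .$$

Now regard $\alpha$ and $\beta$ as free variables in a small fixed square around the origin. There, $V$ and $v_r-\alpha^2V$ are bounded away from zero. The substitutions $y\to-y$ and $(z,y)\to(-z,-y)$ show that $F$ is even in each argument. Each derivative of $F$ of a fixed order is bounded by
$$C(1+\Lambda_r)^C\int_{\mathbb R}\int_{-1}^1(1+|z|)^Ce^{-c(z-\beta\dot m)^2}e^{-c(\alpha zy-\bar m)^2}\,dy\,dz .$$
The last exponential is at most $C(1+|z|+\Lambda_r)^2(1+|\bar m(0)|)^{-2}$. The derivative is therefore $O(\Xi_r(x))$.

Apply Taylor's formula with a remainder of order at least $\kappa/\min(H,1-H)$. Only the monomials $\alpha^{2a}\beta^{2b}=t^{\nu_{ab}(H)}$ occur, and those with $\nu_{ab}(H)\ge\kappa$ can be moved into the remainder. Finally, $F(0,0)=c_*r^Hp_r(m_r(x))$ with $c_*=\{8V(0,0)/\pi\}^{1/2}$. ∎

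In the next two lemmas, $x$ ranges over the pixel centres, possibly omitting some within distance $O(h)$ of $\partial U$. An array $(Z_x)$ is *local* if each $Z_x$ is a function of $S$ and of the noise in $\{(y,\rho):|y-x|\le\rho+Ch\}$. It has *order* $\kappa\ge0$ if, in addition,
$$\mathbb EZ_x^2\lesssim h^H,\qquad\|\mathbb E(Z_x\mid\mathcal F_r)\|_2\lesssim r^{H/2}(h/r)^{H+\kappa}\quad(h\le r\le r_0).$$
For $r\lesssim h$, the second condition follows from the first. By (4), (5) and Lemma 2, the array $I(x+zhe,sh)$ has order zero for fixed $z$ and $s$.

**Lemma 3.** *Let $(Z_x)$ have order $\kappa$. Put $T=\sum_xZ_x$ and $T_r=\mathbb E(T\mid\mathcal F_r)$.*

1. *For $h\le r\le r_0$, we have $h^D\|T-T_r\|_2\lesssim r^{D/2}$.*
2. *If $\kappa<D/2$, then $\|T\|_2\lesssim h^{\kappa-D}$.*
3. *If $\kappa>D/2$, then $\|T\|_2\lesssim h^{-D/2}$, and $h^{D/2}\|T_{Rh}\|_2\lesssim R^{D/2-\kappa}$ for $1\le R\le r_0/h$.*

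*Proof.* Given $\mathcal F_h$, the $Z_x$ are independent at distances larger than $Ch$. Hence $\|T-T_h\|_2^2\lesssim h^{-d}h^H=h^{-D}$.

Let $h\le r\le r'\le\min(2r,r_0)$. Given $\mathcal F_{r'}$, the variables $\mathbb E(Z_x\mid\mathcal F_r)$ are independent at distances larger than $Cr$. There are $O(h^{-d}(r/h)^d)$ closer pairs, so
$$\|T_r-T_{r'}\|_2^2\lesssim h^{-d}(r/h)^d\,r^H(h/r)^{2H+2\kappa}=h^{-D}(r/h)^{D-2\kappa}.$$
The triangle inequality gives $\|T_{r_0}\|_2\lesssim h^{-d}h^{H+\kappa}=h^{\kappa-D}$. All three claims follow by summing over dyadic scales. ∎

We next construct the local time. As $r$ decreases, $L_r=\int_Up_r(m_r(x))\,dx$ is a non-negative martingale. We have $p_r\lesssim r^{-H}$. Also, $\mathbb Ep_r(m_r(x))$ is bounded, being the density of $X(x)$ at zero. The conditional independence used above then gives
$$\|L_r-L_{r'}\|_2^2\lesssim r^d\,r^{-H}=r^D,\qquad r\le r'\le\min(2r,r_0).$$
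Thus $L_r$ converges in $L^2$ to some $L$, with $\mathbb EL=\mathbb EL_{r_0}>0$. The same bounds hold uniformly in $\epsilon$ when $p_r$ is replaced by $p_r*\phi_\epsilon$. Hence $L=\lim_{\epsilon\to0}\int_U\phi_\epsilon(X(x))\,dx$ is the local time at zero.

**Lemma 4.** *Let $Z_x=\sum_i\lambda_iI(x+z_ihe,s_ih)$ be a fixed finite combination of order $\kappa>D/2$, and let $T=\sum_xZ_x$. There is $\sigma\ge0$ such that*
$$h^{D/2}T\to\sigma\sqrt L\,\mathcal N\quad\text{stably},\qquad h^D\,\mathbb ET^2\to\sigma^2\,\mathbb EL .$$
*The ratio $\sigma^2/c_*$ depends only on $d$, $H$, $\psi$ and the combination.*

*Suppose also that all the sites involved lie in $(h/2)\mathbb Z^d$, and that changing the colour at an interior pixel centre, in a neighbourhood of one colour, changes $T$ by a fixed non-zero amount. Then $\sigma>0$.*

*Proof.* **Step 1: the conditional variance.** Fix $R\ge1$. Let $V_n=\operatorname{Var}(T\mid\mathcal F_{Rh})$ and
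$$G_x=\sum_{y\in x+h\mathbb Z^d}\operatorname{Cov}(Z_x,Z_y\mid\mathcal F_{Rh}).$$
This sum has a bounded number of non-zero terms, and $|G_x|\le C_R\,\mathbb E(|Z_x|\mid\mathcal F_{Rh})$. Hence $(G_x)$ is a local array of order zero. By (4), the boundary terms satisfy $h^D\,\mathbb E|V_n-\sum_xG_x|=O(h)$.

Let $X'$ be $m_{Rh}$ plus an independent copy of $Y_{Rh}$, and define $Z'_y$ from $X'$. Then $G_x=\mathbb E(g\mid\mathcal F_{Rh})$, where $g=Z_x\sum_y(Z_y-Z_y')$ and the sum is over the same finitely many $y$. The variable $g$ is a fixed bounded function of the signs of finitely many values $X(x+hz)$ and $X'(x+hz)$. It vanishes when all these signs agree. Write the vector of these values as $X(x)\mathbf 1+h^H\zeta$.

Fix $\rho\le r_0$, condition on $\mathcal F_\rho$, and let $h\to0$. We use three facts.

- The mean of $\zeta$ is $O(h^{1-H})$, because $m_\rho$ is smooth.
- The covariance of $\zeta$ converges to that of a centred Gaussian vector $\zeta_\infty$. This follows from (2), after rescaling the integration variable by $h$, by dominated convergence. The limit depends on $w$ only through the factor $w(0)$.
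- We have $\operatorname{Cov}(X(x),\zeta)=O(h^H)$. Indeed, all the values have the same conditional variance, so the covariance of $X(x)$ with a difference is minus half the variance of that difference.

Conditioning further on $X(x)=h^Hz$ gives
$$h^{-H}\mathbb E(G_x\mid\mathcal F_\rho)=\int p_\rho\big(h^Hz-m_\rho(x)\big)\,\mathbb E\big[g(z\mathbf 1+\zeta)\mid\mathcal F_\rho,X(x)=h^Hz\big]\,dz .$$
Under this conditioning, $\zeta$ has mean $o(1)(1+|z|)$ and the same limiting covariance. For $z\neq0$, the inner expectation thus converges to $\mathbb Eg(z\mathbf 1+\zeta_\infty)$. Since $g(z\mathbf 1+\zeta)=0$ when $\max_i|\zeta_i|<|z|$, it is bounded by $Ce^{-cz^2}$ for small $h$. Therefore, almost surely and uniformly in $x\in U$,
$$h^{-H}\mathbb E(G_x\mid\mathcal F_\rho)\to\sigma_R^2\,p_\rho(m_\rho(x)),\qquad\sigma_R^2=\int\mathbb Eg(z\mathbf 1+\zeta_\infty)\,dz .$$
By scaling, $\sigma_R^2$ is proportional to $\sqrt{w(0)}$, as is $c_*$.

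Summing over $x$ gives $h^D\,\mathbb E(\sum_xG_x\mid\mathcal F_\rho)\to\sigma_R^2L_\rho$. Apply Lemma 3(1) and let $\rho\to0$. Since $h^D\sum_xG_x$ is bounded in $L^2$ by Lemma 3(2), we conclude that
$$h^DV_n\to\sigma_R^2L\quad\text{in }L^1.\tag{6}$$

**Step 2: the normal approximation.** We use Theorem 2.6 of Chen and Shao (2004). For a centred $m$-dependent field on a finite subset of $\mathbb Z^d$ whose sum has variance one, the Kolmogorov distance of the sum from $\mathcal N(0,1)$ is at most $75(10m+1)^{2d}$ times the sum of the third absolute moments.

Given $\mathcal F_{Rh}$, the terms of $T-T_{Rh}$ are centred, bounded and $m$-dependent, with $m$ independent of $n$. By (4), their conditional third absolute moments add up to $O_{\mathbb P}(h^{-D})$. Apply the theorem where $h^DV_n\ge\epsilon$, and Chebyshev's inequality elsewhere. Letting $\epsilon\to0$ and using (6), we get
$$\mathbb E\big[\exp\{iuh^{D/2}(T-T_{Rh})\}\mid\mathcal F_{Rh}\big]\to\exp(-u^2\sigma_R^2L/2)\quad\text{in probability}.$$
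We may multiply by any bounded $\mathcal F_\rho$-measurable variable and take expectations. The $\mathcal F_\rho$ generate the whole $\sigma$-field, so the convergence is stable.

By (6), $h^D\|T-T_{Rh}\|_2^2\to\sigma_R^2\,\mathbb EL$. Thus $\sigma_R$ is non-decreasing in $R$, and it is bounded by Lemma 3(3). Let $\sigma$ be its limit. The same lemma shows that $h^{D/2}T_{Rh}$ is negligible in $L^2$ as $R\to\infty$. Both convergence statements follow.

**Step 3: positivity.** The spectral density of $Y_{r_0}$ is at least $c(1+|\omega|)^{-2H-d}$. Its covariance matrix on $(h/2)\mathbb Z^d$ therefore dominates a multiple of $h^{2H}$ times the identity. On this lattice we can write $X=X''+c\,h^H\chi$, where the $\chi(x)$ are independent standard normal variables, independent of the Gaussian field $X''$.

Choose a number of order $h^{-d}$ of interior pixel centres, spaced so that no $Z_x$ involves two of them. Condition on everything except $\chi$ at these centres. Then $T$ is a constant plus a sum of independent terms, one for each chosen centre.

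Fix one chosen centre. With probability at least $ch^H$, we have $|X''|\le Ch^H$ at all the sites in its neighbourhood. Indeed, $X''$ at the centre has a density bounded below near zero, and by Gaussian regression the increments remain of order $h^H$ given its value. With a further probability bounded below, $\chi$ makes $X$ positive at all the other sites of the neighbourhood. On this event, both colours at the centre have conditional probability bounded below, and they give values of $T$ that differ by a fixed amount. Hence $\operatorname{Var}T\gtrsim h^{-d}h^H=h^{-D}$, and $\sigma>0$. ∎

### A.3 Proofs for the estimator

*Proof of Proposition 1.* Fix $s>0$. For fixed $r$, Lemma 2 shows that $h^D\sum_x\mathbb E[I(x,sh)\mid\mathcal F_r]\to c_*s^HL_r$ in $L^2$. Lemma 3(1) then gives
$$h^D\sum_xI(x,sh)\to s^H\ell\quad\text{in }L^2,\qquad\ell=c_*L .\tag{7}$$
This proves the first assertions. If $X$ does not take both signs, the counts vanish almost surely, and so does $\ell$.

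For the converse, let $d\ge2$. By continuity, the event that $X$ takes both signs is a countable union of events
$$E=\{X>0\text{ on }\mathcal B,\ X<0\text{ on }\mathcal B+u\}.$$
Here $\mathcal B$ is a closed $(d-1)$-dimensional disc, $u$ is a vector transversal to it, and both discs lie in $U$. Let $E_r\in\mathcal F_r$ be the same event for $m_r$. Since $m_r\to X$ uniformly on $U$ in probability, $\mathbb P(E\setminus E_r)\to0$.

On $E_r$, every segment $[y,y+u]$ with $y\in\mathcal B$ contains a zero of $m_r$. Pick $y$ uniformly in $\mathcal B$, and then a uniform point in the part of its segment where $|m_r|\le r^H$. The law $\vartheta$ of this point is $\mathcal F_r$-measurable and has a bounded density. It gives mass $O(\rho^{d-1})$ to every ball of radius $\rho$.

Given $\mathcal F_r$, consider the martingale $\int p_\rho(m_\rho)\,d\vartheta$ for $\rho\le r$. It starts above $cr^{-H}$, and its limit vanishes when $L=0$. We have $\mathbb E[p_\rho(m_\rho(x))^2\mid\mathcal F_r]\lesssim\rho^{-H}r^{-H}$. The increment between scales $2\rho$ and $\rho$ therefore has conditional variance $O(\rho^{d-1-H}r^{-H})$. As $d-1-H>0$, these variances add up to $O(r^{d-1-2H})$. Chebyshev's inequality gives $\mathbb P(E_r,L=0)\lesssim r^{d-1}$. Hence $\mathbb P(E,L=0)=0$. ∎

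*Proof of Proposition 2.* Let $Z_x=\sum_j\pi_j(H)I(x,2^jh)$, so that $T(H)=\sum_xZ_x$. For any real $\lambda$,
$$\sum_j\pi_j(H)(2^jh/r)^\lambda=(h/r)^\lambda P_H(2^\lambda).$$
This vanishes when $\lambda=H+\nu_{ab}(H)$ with $(a,b)\in\mathcal K$. By Lemma 2, (4) and (5), the array has order
$$\kappa=\min_{(a,b)\notin\mathcal K}\nu_{ab}(H)>D/2 .$$
Lemma 3(3) gives the first bound. Similarly, the leading term cancels in $I(x,2^jh)-2^{jH}I(x,h)$. This array has order $\kappa_0$, and Lemma 3(2) gives the second bound.

Under (H1), the constants in Lemmas 1–3 are uniform on the parameter sets of Proposition 3. Indeed, $H$, $1-H$ and $\kappa-D/2$ stay away from zero, and only finitely many derivatives of $\mu$ are used. ∎

*Proof of Proposition 3.* The function $\eta\mapsto P_\eta(2^H)$ has a simple zero at $H$, because $\nu_{ab}(H)>0$ for $(a,b)\ne(0,0)$. With $E_j=N_j-2^{jH}N_0$,
$$T(\eta)/N_0=P_\eta(2^H)+\sum_j\pi_j(\eta)E_j/N_0 .\tag{8}$$
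There are therefore constants $c,c',\delta>0$ with the following property. If $N_0>0$ and $\max_j|E_j|\le cN_0$, then:

- $|T'|\ge c'N_0$ on $[H-\delta,H+\delta]$;
- $T$ has a zero within $\delta/4$ of $H$;
- $|\widetilde H-H|\le\delta/4$.

That zero is then $\widehat H$, and $|\widehat H-H|\le|T(H)|/(c'N_0)$. The probability in the statement is thus at most
$$\mathbb P\big(\max_j|E_j|>c\,\epsilon n^D\big)+\mathbb P\big(|T(H)|>c'\epsilon u\,n^{D/2}\big).$$
Proposition 2 and Markov's inequality conclude the proof. ∎

### A.4 Proof of the lower bound

*Proof of Proposition 4.* For $|\theta|\le1/\log n$, the factor $n^\theta$ is bounded above and away from zero. It therefore suffices to bound the information at $\theta=0$, with constants locally uniform in $(H,\varsigma)$. The total variation bound then follows by integrating the square root of the information over $\theta$.

We write the score as a sum over scales. We then show that, at scale $r$, the image retains only a fraction $O(r^H)$ of its variance.

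**Step 1: layers.** Take $r_0=1/4$ and a small constant $w$ in (1). In law on $U$,
$$X=X'+Y_{r_0},$$
where $X'$ is an independent Gaussian field with mean $\mu$, with variance bounded above and away from zero, and with $\|X'(x)-X'(y)\|_2\lesssim|x-y|^H$. For the Matérn field, this follows by subtracting spectral densities. For the fractional Brownian field, split the field $Y_{r_0}$ of (3) into two independent halves and add one of them to $S$.

Let $J=\lceil\log_2n\rceil$ and $r_j=2^{-j}r_0$. For $j<J$, layer $j$ consists of the scales in $(r_{j+1},r_j]$. Layer $J$ consists of the scales in $(0,r_J]$. Write $Y_{r_0}(x)=W(k_x)$. Let $Y^{(j)}(x)=W(k_{j,x})$ be its part in layer $j$, with spectral density $f_j$.

Differentiate the covariance of $X_\theta$ at $\theta=0$. In both models, the result has the form
$$\dot C(x,y)=b(x,y)+\int_{|\omega|>1}e^{i\omega\cdot(x-y)}g(\omega)\,d\omega,\qquad|g(\omega)|\lesssim\big(1+\big|\log(h|\omega|)\big|\big)|\omega|^{-2H-d}.\tag{9}$$
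The function $g$ is real and even. The kernel $b$ is smooth near $U\times U$, and each of its derivatives is $O(\log n)$. It collects the low frequencies. In the fractional Brownian case, it also contains the terms depending on $x$ or $y$ alone, which are smooth because $0\notin U$.

**Step 2: a representation of the score.** We construct symmetric Hilbert–Schmidt operators $\mathcal A_b,\mathcal A_0,\dots,\mathcal A_J$ whose sum $\mathcal A$ satisfies $\langle k_x,\mathcal Ak_y\rangle=\dot C(x,y)$ at all pixel centres. The operator $\mathcal A_j$ will act only on layer $j$ above $[0,3]^d$, and
$$\|\mathcal A_b\|_{HS}\lesssim\log n,\qquad\|\mathcal A_j\|_{HS}\lesssim(J-j+1)\,2^{jd/2}.\tag{10}$$

Let $j<J$. Since $\psi\ge0$, its Fourier transform is bounded below on the unit ball. By (2), $f_j\gtrsim2^{-j(2H+d)}$ on the band $2^j<|\omega|\le2^{j+1}$. Let $a_j=g/f_j$ on this band, and $a_j=0$ elsewhere. Then $|a_j|\lesssim J-j+1$.

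Let $\Pi_j(\omega)$ be the rank-one projection of $L^2(d\rho)$ onto the spatial Fourier transform $\hat k_{j,0}(\omega,\cdot)$. Consider the spatial convolution operator with symbol $a_j(\omega)\Pi_j(\omega)$. By Plancherel's identity, it reproduces the contribution of band $j$ to (9). Let $\mathcal A_j$ be its compression to the spatial region $[0,3]^d$, which contains the supports of the $k_{j,x}$ for $x\in U$. Then $\|\mathcal A_j\|_{HS}^2\lesssim\int a_j^2$, as required.

For $j=J$, let $\Sigma$ be the covariance matrix of $Y^{(J)}$ at the pixel centres. Let $\mathsf G$ be the matrix contributed to (9) by $|\omega|>2^J$. Periodizing the spectral densities gives
$$\Sigma\succeq c\,h^{2H}\mathrm{Id},\qquad\|\mathsf G\|_{op}\lesssim h^{2H}.$$
Let $\mathsf K$ map the coordinate vector of $x$ to $k_{J,x}$, and set $\mathcal A_J=\mathsf K\Sigma^{-1}\mathsf G\Sigma^{-1}\mathsf K^*$. This operator reproduces $\mathsf G$, and $\|\mathcal A_J\|_{HS}^2=\|\Sigma^{-1/2}\mathsf G\Sigma^{-1/2}\|_{HS}^2\lesssim n^d$.

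Finally, extend $b$ to a smooth symmetric kernel with compact support. Let $f_Y\gtrsim(1+|\omega|)^{-2H-d}$ be the spectral density of $Y_{r_0}$. The map $k_x\mapsto e^{i\omega\cdot x}f_Y(\omega)^{1/2}$ preserves inner products. Through this map, $b$ is represented by an operator $\mathcal A_b$ with
$$\|\mathcal A_b\|_{HS}^2\lesssim\iint\frac{|\hat b(\omega,\omega')|^2}{f_Y(\omega)f_Y(\omega')}\,d\omega\,d\omega'\lesssim\log^2n .$$

Let $I_2(\mathcal A)$ denote the double Wiener integral of the kernel of $\mathcal A$. For a smooth compactly supported function $F$ of the values of $X$ at the pixel centres, two Gaussian integrations by parts give
$$\mathbb E[F\,I_2(\mathcal A)]=\sum_{x,y}\dot C(x,y)\,\mathbb E\,\partial_x\partial_yF=2\,\partial_\theta\mathbb E_\theta F\big|_{\theta=0}.$$
These values form a non-degenerate Gaussian vector. Its score is thus the conditional expectation of $I_2(\mathcal A)/2$ given the vector. Consequently, the score of the image is $\mathbb E[I_2(\mathcal A)\mid\text{image}]/2$.

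**Step 3: the image reveals little of each layer.** We prove that
$$\big\|\mathbb E[I_2(\mathcal A_j)\mid\text{image}]\big\|_2^2\lesssim r_j^H\,\|\mathcal A_j\|_{HS}^2,\qquad0\le j\le J.\tag{11}$$

Put $r=r_j$ and partition $[0,3]^d$ into cubes $Q$ of side $r$. Let $W_Q$ be the noise of layer $j$ above $Q$, and let $Y_Q$ be its contribution to the field. It vanishes outside the $r$-neighbourhood $Q^+$ of $Q$. Each point belongs to at most $q_0$ of the sets $Q^+$, where $q_0$ depends only on $d$. By Dudley's bound and Gaussian concentration, $M_Q=r^{-H}\sup|Y_Q|$ satisfies $\mathbb P(M_Q\ge t)\le Ce^{-ct^2}$.

The field $X^\circ=X-Y^{(j)}$ is independent of the $W_Q$. Set
$$t_Q=\frac1{q_0r^H}\inf_{Q^+\cap U}|X^\circ|,$$
with $\inf\emptyset=\infty$. Call $Q$ *active* if $M_Q\ge t_Q$. Call $Q$ *revealed* if $Q^+$ meets $(Q')^+$ for some active $Q'$. Let $\mathcal H$ be generated by $X^\circ$, the set of active cubes, and the $W_Q$ of the revealed cubes.

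The image is $\mathcal H$-measurable. Indeed, if $x\in Q^+$ for some active $Q$, all the cubes contributing at $x$ are revealed, so $X(x)$ is known. Otherwise $|Y^{(j)}(x)|<|X^\circ(x)|$, and $X(x)$ has the sign of $X^\circ(x)$. By Jensen's inequality, it is enough to prove (11) with $\mathcal H$ in place of the image.

Let $\varpi_Q=\mathbb P(Q\text{ is revealed}\mid X^\circ)$. Then $\varpi_Q^{1/2}\lesssim\sum_{Q'}(1+t_{Q'})^{-2}$, where $Q'$ ranges over $Q$ and its boundedly many neighbours. Fix such a $Q'$ and a point $x_0\in(Q')^+\cap U$. We have $|X^\circ(x_0)|/r^H\le q_0t_{Q'}+\Lambda$, where $\Lambda$ is the oscillation of $r^{-H}X^\circ$ on $(Q')^+\cap U$. Dudley's bound gives $\mathbb E\Lambda\lesssim1$. Hence Lemma 1 yields
$$\mathbb E\,\varpi_Q^{1/2}\lesssim r^H.\tag{12}$$

Split the double integral according to the cubes:
$$I_2(\mathcal A_j)=\sum_QS_Q+\sum_{Q<Q'}S_{QQ'}.$$
Here $S_Q$ is a centred function of $W_Q$, and $S_{QQ'}$ is bilinear in $(W_Q,W_{Q'})$. The squared $L^2$ norms of all these terms add up to $2\|\mathcal A_j\|_{HS}^2$. By hypercontractivity, their $L^4$ and $L^2$ norms are comparable. Given $\mathcal H$, the unrevealed $W_Q$ are independent. Each has its original law conditioned on $M_Q<t_Q$, and this law is symmetric.

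It follows that $\mathbb E(S_{QQ'}\mid\mathcal H)$ equals $S_{QQ'}$ if both cubes are revealed, and zero otherwise. Changing the sign of one $W_Q$ preserves the joint law and the set of revealed cubes. These conditional expectations are therefore orthogonal for distinct pairs. By the Cauchy–Schwarz inequality given $X^\circ$, and by (12), each has second moment at most $Cr^H\|S_{QQ'}\|_2^2$.

For the remaining terms, $\zeta_Q=\mathbb E(S_Q\mid\mathcal H)$ equals $S_Q$ if $Q$ is revealed. Otherwise it equals $s_Q=\mathbb E(S_Q\mid X^\circ,\ Q\text{ inactive})$. Let $p\le\varpi_Q$ be the probability, given $X^\circ$, that $Q$ is active. Since $S_Q$ is centred,
$$(1-p)s_Q^2\le\|S_Q\|_2^2\min\Big\{1,\frac p{1-p}\Big\}\le2p\,\|S_Q\|_2^2 .$$
Thus $\mathbb E(\zeta_Q^2\mid X^\circ)\lesssim\varpi_Q^{1/2}\|S_Q\|_2^2$. Given $X^\circ$, each $\zeta_Q$ is centred and depends only on the noise in $Q$ and its neighbours. Consequently,
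$$\Big\|\sum_Q\zeta_Q\Big\|_2^2\lesssim\sum_Q\|\zeta_Q\|_2^2\lesssim r^H\sum_Q\|S_Q\|_2^2 .$$
This proves (11).

**Step 4: summation.** By (10) and (11), the square root of the Fisher information is at most
$$C\log n+C\sum_{j=0}^J(J-j+1)\,2^{j(d-H)/2}\lesssim n^{D/2}.\qquad∎$$

*Proof of Corollary 1.* Replacing $\mathbb P_\theta$ by $\mathbb P_0$ in the second term costs at most $Cu$, by Proposition 4. The two events then cover $\mathcal E$. ∎

### A.5 Proofs of the limit theorems

*Proof of Proposition 5.* The order computations in the proof of Proposition 2 hold throughout model (3). Lemma 4 therefore applies to $T(H)$. Changing one pixel in a neighbourhood of one colour increases every $N_j$ by two. It changes $T(H)$ by $2P_H(1)\ne0$, so $\sigma>0$.

On $\{L>0\}$, we have $E_j/N_0\to0$ in probability by (7). Put $\dot P=\partial_\eta P_\eta(2^H)|_{\eta=H}\neq0$. By (8) and the argument following it, $\widehat H$ is consistent and
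$$\sqrt{N_0}\,(\widehat D-D)=\frac{h^{D/2}T(H)}{(h^DN_0)^{1/2}\{\dot P+o_{\mathbb P}(1)\}}.$$
The numerator converges stably to $\sigma\sqrt L\,\mathcal N$, and $h^DN_0\to c_*L$. The result follows with $v=\sigma^2/(c_*\dot P^2)$. ∎

*Proof of Proposition 6.* Here $D=1-H$. Put $\bar C_n=n^{-D}C_n=h^D\sum_xI(x,h/2)$, where the sum is over all the pixel centres. By (7), $\bar C_n\to2^{-H}\ell$ in $L^2$.

Fix an integer $k\ge2$. Let $x_1,\dots,x_k$ be the centres of the $k$ equal subintervals of the pixel centred at $x$. Then $\bar C_n-\bar C_{kn}=h^D\sum_xZ_x$, where
$$Z_x=I(x,h/2)-k^{-D}\sum_{i=1}^kI\big(x_i,h/(2k)\big).$$
Apply Lemma 2 with $\kappa=\min(2H,2-2H)\le1$. The leading term of $\mathbb E(Z_x\mid\mathcal F_r)$ is
$$c_*(h/2)^H\Big\{p_r(m_r(x))-\frac1k\sum_{i=1}^kp_r(m_r(x_i))\Big\}.$$
The derivative of $p_r(m_r(\cdot))$ is bounded by $Cr^{-H-1}\Xi_r$. By (5), the leading term thus has $L^2$ norm $O(r^{H/2}(h/r)^{H+1})$. Hence $(Z_x)$ has order $\kappa$, and $\kappa>D/2$ because $H>1/5$.

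Lemma 3(3) with $k=2$ gives $\|\bar C_n-\bar C_{2n}\|_2\lesssim n^{-D/2}$. Telescoping, we obtain
$$\|\bar C_{kn}-2^{-H}\ell\|_2\le C(kn)^{-D/2},\tag{13}$$
with $C$ independent of $k$. By Lemma 4, $n^{D/2}(\bar C_n-\bar C_{kn})$ converges stably to $\sigma_k\sqrt L\,\mathcal N$, and its $L^2$ norm tends to $\sigma_k(\mathbb EL)^{1/2}$. By (13), the sequence $(\sigma_k)$ is Cauchy. Let $\sigma_\infty$ be its limit. Using (13) again, the stated convergence holds with $v'=\sigma_\infty^2/c_*$.

It remains to check that $v'>0$. For $k=2$, changing the colour at a pixel centre in a neighbourhood of one colour changes $\sum_xZ_x$ by $-2^{1-D}$. Hence $\sigma_2>0$. The triangle inequality gives $\sigma_2\le(1+2^{-D/2})\sigma_\infty$, so $\sigma_\infty>0$. ∎
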